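# The geometric part of quotients of MGL over arbitrary fields and Dedekind domains

Claude

*Autonomous unpublished manuscript*

## 0. Introduction

### Known results

Let $\mathbb L$ be the Lazard ring, and let $E$ be a localization of a quotient of $MGL$ by polynomial generators of $\mathbb L$ and possibly a prime. Levine and Tripathi [LT] compute the slices of $E$. Over a field $k$ of characteristic zero they deduce that
$$\Omega_*(X)\otimes_{\mathbb L}E_{2*,*}(k)\cong E^{BM}_{2*,*}(X).\tag{0}$$
Here $E^{BM}_{a,b}(X)=E_X^{2m-a,m-b}(M)$, for $X$ closed in a smooth $M$ of relative dimension $m$. The case $E=MGL$ is Levine's theorem [Le]. Both results rest on [LM], which uses resolution of singularities and weak factorization.

Bachmann and Hopkins [BH] have since proved the Hopkins–Morel isomorphism over every base. This supplies the input for the slice computation of [LT] in general, and I claim nothing new about slices. This paper extends (0).

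Outside characteristic zero, the geometric side is derived algebraic cobordism [AY, An1]. The best results I know are the following.

* Over a field or a suitable henselian discrete valuation ring, after inverting the residue characteristic, Annala [An2] proves that classical cycles generate and that restriction to open subschemes is surjective. With the same coefficients he identifies the cobordism ring of a field with $\mathbb L$ in dimensions at most $2$.
* Annala conjectures that the cobordism ring of every Noetherian local ring is $\mathbb L$ [An2, Conjecture 1.1]. This was known for fields of characteristic zero. Localization and the comparison with $MGL$ are posed as open problems in [An3].
* On the homotopical side, Chen and Ding [CD] prove $MGL_{2*,*}(R)=\mathbb L$ for regular local rings $R$, assuming the resolution of singularities announced in December 2026.

### New results

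We use the universal precobordism of Annala–Yokura, written $\omega$. The group $\omega^c(T)$ is generated by projective quasi-smooth maps $V\to T$ of virtual relative dimension $-c$, with disjoint union as sum. The relations are
$$[W_0]=[D_1]+[D_2]-[\mathbb P_{D_1\cap D_2}(\mathcal O(D_1)\oplus\mathcal O)]$$
for projective quasi-smooth $W\to\mathbb P^1\times T$ with $W_\infty=D_1+D_2$. For $X$ over a base $S$, the group $\omega_n(X)$ is defined in the same way from projective maps $V\to X$, with $V$ quasi-smooth over $S$ of virtual relative dimension $n$.

Let $S$ be the spectrum of a field or of an excellent Dedekind domain, and let $\ell$ be a prime. An *$\ell'$-alteration* is a projective, surjective, generically finite map of integral schemes, of degree prime to $\ell$. Consider the condition:

**(R$_\ell$)** Every integral quasi-projective $S$-scheme has an $\ell'$-alteration with regular source.

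By Gabber's theorem [ILO, Exposé X], it holds whenever $\ell$ is invertible on $S$.

Let $\mathcal C$ be the closure under colimits of the $MGL$-modules $\Sigma^{2n,n}MGL$, $n\in\mathbb Z$. It contains all quotients of $MGL$ by homogeneous elements of $\mathbb L$, and their localizations. In particular it contains all the spectra in (0), such as $BP\langle n\rangle$, $E(n)$, $k(n)$ and $K(n)$.

**Theorem A.** *Assume (R$_\ell$), and let $X$ be quasi-projective over $S$. After localization at $\ell$, the natural maps*
$$\omega_*(X)\to MGL^{BM}_{2*,*}(X),\qquad \omega_*(X)\otimes_{\omega_*(S)}E_{2*,*}(S)\to E^{BM}_{2*,*}(X)\quad(E\in\mathcal C)$$
*are isomorphisms. If $\operatorname{Pic}S=0$, then $\omega_*(S)_{(\ell)}=\mathbb L_{(\ell)}$.*

Thus the analogue of (0) holds unconditionally over every field, perfect or not, after inverting the exponential characteristic. It also holds in mixed characteristic, at primes invertible on the base. The localization sequence for $\omega_*$ follows with the same coefficients.

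At the remaining primes the theorem is conditional on (R$_\ell$). The announced resolution theorem, as stated in [CD, §1], implies (R$_\ell$) for all $\ell$ over perfect fields and over $\mathbb Z$. Granting it, Theorem A holds integrally over these bases.

In characteristic zero, Theorem A and [Le] give $\omega_*=\Omega_*$ over a field, so Theorem A contains (0). I make no claim about the Levine–Morel presentation by smooth cycles in positive characteristic.

The main new ingredient is integral and unconditional. Its proof uses neither resolution nor alterations.

**Theorem B.**

1. *Let $T$ be a quasi-projective scheme over a Noetherian ring of finite dimension. Then $\omega^*(T)$ vanishes in large degrees and is generated over $\mathbb L$ by elements of degree $\ge0$.*
2. *For every Noetherian local ring $A$, the map $\mathbb L\to\omega^*(\operatorname{Spec}A)$ is an isomorphism.*

The ring in Annala's conjecture is a quotient of $\omega^*(\operatorname{Spec}A)$ into which $\mathbb L$ injects [An2, §2.3]. So part 2 proves that conjecture.

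The plan for Theorem B comes from Quillen [Qu], who combines a divisibility given by power operations with finiteness. We replace finiteness by a bounded-exponent statement (§2). We obtain divisibility from a construction that also works at the residue characteristic (§3). It is related to Rost's degree formula and Vishik's symmetric operations.

## 1. Preliminaries

Schemes and derived schemes are quasi-projective over some Noetherian ring of finite dimension. Fibre products and zero loci are derived. The bundle $\mathbb P(V)$ parametrizes lines, $\xi=c_1(\mathcal O(1))$, and $\int$ denotes pushforward to the base.

We use the following facts from [AY], [An1] and [An2, §2].

* $\omega^*$ is a contravariant functor to graded rings. It has pushforwards along projective quasi-smooth maps, satisfying base change and the projection formula.
* Vector bundles have nilpotent Chern classes satisfying the Whitney formula. The top Chern class $e(V)$ is the class of the zero locus of any section.
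* First Chern classes obey a formal group law. The resulting map $\mathbb L\to\omega^*(T)$, sending $\mathbb L_n$ to degree $-n$, is injective for $T\neq\emptyset$.
* If $V$ has rank $e$, then $\omega^*(\mathbb P(V))$ is free over $\omega^*(T)$ on $1,\xi,\dots,\xi^{e-1}$.
* For $X$ regular over $S$, we have $\omega_*(X)=\omega^*(X)$ up to reindexing.

We also use derived blow-ups [KR]. Let $Y\subset T$ be a quasi-smooth closed immersion with normal bundle $N$. Then $\mathrm{Bl}_YT\to T$ is projective and quasi-smooth, commutes with base change, and has exceptional divisor $\mathbb P(N)$. It contains the classical blow-up of the truncations.

Put $M(Y/T)=\mathrm{Bl}_{Y\times0}(T\times\mathbb P^1)$. Its fibre over $0$ is the sum of the divisors $\mathrm{Bl}_YT$ and $\mathbb P(N\oplus\mathcal O)$. It contains $Y\times\mathbb P^1$ as a quasi-smooth closed subscheme disjoint from $\mathrm{Bl}_YT$. This subscheme meets $\mathbb P(N\oplus\mathcal O)$ in the section $\mathbb P(\mathcal O)=Y$, which is the zero locus of a section of $N(1)$.

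Put $B^*=\omega^*/\mathbb L_{>0}\,\omega^*$. In $B^*$, first Chern classes are additive.

**Lemma 1.1.** *The following hold in $B^*$.*

(a) *If $V$ has rank $e$, then $\int_{\mathbb P(V)}\xi^i$ is $0$ for $i<e-1$ and $1$ for $i=e-1$.*

(b) *Let $C$ be a divisor in an affine line bundle over $T$, given locally by a monic polynomial of degree $m$. Then $[C\to T]=m$. For $C\subset\mathbb A^1_T$ this holds already in $\omega^*$.*

(c) *Let $Y\subset T$ be quasi-smooth of codimension $c\geq1$, with blow-up $\tau$ and exceptional divisor $D$. Then $\tau_*1=1$, $\tau_*D^j=0$ for $0<j<c$, and $\tau_*(-D)^c=-[Y]$.*

*Proof.* (a) Induct on $e$, the case $e=1$ being trivial. Put $a_i=\int\xi^i$, and let $\xi'$ be the hyperplane class of $\mathbb P(V^\vee)$. The incidence divisor in $\mathbb P(V)\times_T\mathbb P(V^\vee)$ has class $\xi+\xi'$. It is the projectivization of a bundle of rank $e-1$ on $\mathbb P(V^\vee)$. Hence $a_{i+1}+a_i\xi'=\delta_{i,e-2}$ for $0\le i\le e-2$. Since $1$ and $\xi'$ are linearly independent, (a) follows.

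(b) Compactify to a $\mathbb P^1$-bundle. The class of $C$ is $m\xi$ plus a class from $T$, so (a) applies. On $\mathbb P^1_T$ we have $\xi^2=0$, so $c_1(\mathcal O(m))=m\xi$ in $\omega^*$ as well.

(c) Comparing two fibres of $M(Y/T)$ gives $1=\tau_*1+[\mathbb P(N\oplus\mathcal O)]$, and the last term vanishes by (a). The other claims follow from (a) and $D|_D=-\xi$. ∎

## 2. Moving cycles

In this section $T$ is a classical scheme, quasi-projective over a ring $A$. Let $d$ be $\dim A$ plus the largest fibre dimension of $T\to\operatorname{Spec}A$.

Let $W\to T$ be projective and quasi-smooth, of virtual relative dimension $v$. For a geometric fibre $W_s$, put
$$\Sigma(W_s)=\{(x,[\lambda]):0\ne\lambda\in H^{-1}(L_{W_s}|_x)\},$$
where $L_{W_s}$ is the cotangent complex. If $W_s$ is locally cut out by $f_1,\dots,f_c$ in a smooth variety, then $\lambda$ is a linear relation $\sum\lambda_i\,df_i(x)=0$.

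Say that $W$ has *margin $\ge\mu$* if $\dim\Sigma(W_s)\le v-\mu$ for all $s$. Every $W$ has margin $\geq\mu$ for some integer $\mu$, possibly negative. If $W$ has margin $\geq\mu$, each $W_s$ is smooth of dimension $v$ outside a closed set of dimension at most $v-\mu$.

A *$\mu$-basic class* is a class
$$\int_W c_1(L_1)\cdots c_1(L_a)\in\omega^{a-v}(T),$$
where $W$ has margin $\ge\mu$ and each $L_i$ is the hyperplane bundle of a closed embedding of $W$ in a projective space over $T$.

Let $\Lambda\subset\omega^*(\operatorname{Spec}\mathbb Z)$ be the subring generated by $\mathbb L$ and the classes $[\mathbb P^n]$. It lies in degrees $\le0$. By Lemma 1.1(a), its elements of negative degree vanish in $B^*$.

Blowing up a cycle in an ambient space and cutting by divisors is also used in [KV] and [CD, Theorem 3.1]. Here we use it to increase the margin.

**Lemma 2.1.** *For every $\mu$, the $\mu$-basic classes generate $\omega^*(T)$ over $\Lambda$.*

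*Proof.* *Step 1.* Let $W$ have margin $\ge\nu$ and let $V$ be a vector bundle on $W$. We find $W'$ of margin $\ge\nu+2$ and a bundle $V'$ on it with $\int_We(V)=\int_{W'}e(V')$.

Embed $W$ in $\mathbb P^n_T$, with normal bundle $N_0$. Both $V$ and $N_0$ are pulled back along a map from $W$ to a product $G$ of Grassmannians. Embed $W$ in $P=\mathbb P^n_T\times G$. Its normal bundle $N$ is an extension of $N_0$ by the pullback of $T_G$. So $V$ extends to a bundle $\tilde V$ on $P$, and the associated graded of $N$ extends to a bundle $\tilde N$.

Take $W'=M(W/P)$, with exceptional divisor $D$, and put
$$V'=\mathcal O(D)\oplus\tilde N(-D)\oplus\tilde V.$$
The Euler class of the first summand cuts out $D$. That of the second cuts out the section $W\subset D$. This proves the equality of classes.

In a geometric fibre, let $f_1,\dots,f_c$ be local equations of $W\times0$ in $P\times\mathbb P^1$. A chart of $W'$ has equations $f_i-u_if_1=0$ for $2\le i\le c$. Consider a nonzero relation
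$$\sum_{i\ge2}\lambda_i(df_i-u_i\,df_1-f_1\,du_i)=0.$$
It forces $f_1=0$. It then amounts to a relation $\sum_{i\ge1}\lambda_i\,df_i=0$ at a point of $W$, with $\sum\lambda_iu_i=0$ and $u_1=1$. So $\Sigma(W'_s)$ maps to $\Sigma(W_s)$ with fibres $\mathbb P^{c-2}$. The virtual dimension has increased by $c$, so the margin has increased by $2$.

*Step 2.* If $V$ has rank $e$, some $\Lambda$-polynomial in Chern classes of $V$ and of line bundles on $\mathbb P(V)$ pushes forward to $1$ on $W$.

To see this, twist $V$ so that it is a subbundle of $\mathcal O^n$. Then $\mathbb P(V)$ is the zero locus of a section of $(\mathcal O^n/V)(1)$ on $\mathbb P^{n-1}_W$. Hence the pushforward $u$ of $\xi^{e-1}$ is a $\Lambda$-polynomial in the Chern classes of $V$, with constant term $1$. By nilpotence, $u^{-1}\xi^{e-1}$ has the required form.

*Step 3.* Start with any cycle and $V=0$. Repeat Step 1 until the margin is at least $\mu$. Then pass to the flag bundle of the resulting vector bundle, which preserves the margin. By Step 2, our class becomes the pushforward of a $\Lambda$-polynomial in first Chern classes. Write each line bundle as a ratio of very ample ones and apply the formal group law. ∎

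**Lemma 2.2.** *Let $Z\subset\mathbb A^n_T$ be closed, of codimension $>d$ in every fibre over $T$. Then pullback from $T$ to $\mathbb A^n_T\setminus Z$ is injective on $\omega^*$ and on $B^*$.*

*Proof.* The fibres of $Z$ over $\operatorname{Spec}A$ have dimension $<n-\dim A$. So the closure of the constructible image of $Z$ in $\operatorname{Spec}A[t_1,\dots,t_n]$ is defined by an ideal of height $>\dim A$. By Suslin's monic polynomial theorem [La, III.3], after a change of variables this ideal contains a polynomial $g$ monic in $t_1$.

For $j\ge1$, the equations $t_2=\dots=t_n=0$ and $t_1^jg+1=0$ define a finite cover of $T$ that avoids $Z$. By Lemma 1.1(b), the kernel of the pullback is killed by its degree $j+\deg_{t_1}g$. Take two consecutive values of $j$. ∎

**Proposition 2.3.** (a) *$\omega^c(T)=0$ for $c>d$.* (b) *For $q>0$, the group $B^{-q}(T)$ is killed by $(q+d+1)!$.*

*Proof.* By Lemma 2.1 it suffices to treat a $\mu$-basic class $x$, with $\mu$ as large as we like. Let $\mathbb A^n_T$ parametrize $a$-tuples of linear forms, one for each $L_i$. Let $Y\subset W\times\mathbb A^n$ be their universal zero locus. It is a vector bundle over $W$, and it represents the pullback of $x$ to $\mathbb A^n_T$.

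(a) Take $\mu\ge0$. The image of $Y$ in $\mathbb A^n_T$ has fibrewise codimension at least $a-v>d$. Apply Lemma 2.2.

(b) Now $v-a=q$. Take $\mu>q+d$ and put $r=2q+d+1$. Enlarge the parameter space by $r+1$ further linear forms for some projective embedding of $W$. In a geometric fibre over $T$ there are three kinds of bad parameters.

* $Y$ meets the singular locus of $W_s$. This has codimension at least $\mu-q$.
* The new forms have a common zero on $Y$. This has codimension at least $r+1-q$.
* The new forms have rank at most $1$ on a length-two subscheme of $Y$ in the smooth locus of $W_s$. Length-two subschemes of that locus form a family of dimension $2v$, so this has codimension at least $2a+r-2v=r-2q$.

All three codimensions exceed $d$. The good parameters form an open set $U$, by properness. Over $U$, the scheme $Y$ is smooth over $T$ and embeds in $P=\mathbb P^r_U$. It is therefore a classical, regularly embedded subscheme of codimension $c=r-q=q+d+1$. By Lemma 2.2 it suffices to show $c!\,[Y\to U]=0$.

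We follow the proof of Riemann–Roch without denominators [Fu, §15.3]. Let $p_c:K_0\to B^c$ be the additive class given by the $c$-th power sum of the Chern roots. Consider $p_c(\mathcal O_{Y\times\mathbb P^1})$ on $M(Y/P)$. It restricts to $p_c(\mathcal O_Y)$ on $P\times\infty$ and to $0$ on $\mathrm{Bl}_YP$. By the Koszul resolution, it restricts to $c!\,e(N(1))$ on $\mathbb P(N\oplus\mathcal O)$. Comparing the two fibres and pushing to $P$ gives
$$p_c(\mathcal O_Y)=c!\,[Y\to P].$$
The group $K_0(P)$ is generated over $K_0(U)$ by the $\mathcal O(j)$. So the left side is a polynomial in $\xi$ over $B^*(U)$, of degree at most $c<r$. Its pushforward to $U$ vanishes by Lemma 1.1(a). ∎

## 3. Divisibility

**Proposition 3.1.** *Let $Y\to T$ be projective and quasi-smooth, of virtual relative dimension $q>0$. Then $[Y]\in\ell B^{-q}(T)_{(\ell)}$ for every prime $\ell$.*

Throughout this section we work in $B^*_{(\ell)}$ and put $w=(\ell-1)!$.

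### Root covers

A *root cover* of a stack is a finite tower of covers $\{z^m=s\}$, where $s$ is a section of the $m$-th power of a line bundle and $\ell\nmid m$.

Let $\mathcal X$ be a stack, smooth and proper over a scheme $T$, with finite diagonal. Call $\mathcal X$ *admissible* if it carries a line bundle $\mathcal L$ with two properties:

* every geometric stabilizer embeds in $\mu_w$ through its action on $\mathcal L$;
* $\mathcal L^w$ descends to an ample bundle on the coarse space.

The first property makes $\mathcal X$ tame, and implies that the $w$-th power of every line bundle descends ([AOV]; [Al, Theorem 10.3]).

An admissible stack has a root cover that is a scheme. Choose a large multiple $m$ of $w$, prime to $\ell$, and adjoin $m$-th roots of finitely many sections generating $\mathcal L^m$. On the resulting cover $X'$, the bundle $\mathcal L$ is globally generated, so all stabilizers are trivial. Thus $X'$ is finite over the coarse space. It is projective and syntomic over $T$.

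For a polynomial $\gamma$ in first Chern classes of line bundles on $\mathcal X$, define
$$\int_{\mathcal X}\gamma=\deg(X'/\mathcal X)^{-1}\int_{X'}\gamma .$$
The fibre product of two such covers is a root cover of each. So by Lemma 1.1(b), any root cover that is a scheme gives the same answer. The definition commutes with base change.

**Lemma 3.2.** *Let $\mathcal A$ be a graded $\mathcal O_T$-algebra that is locally polynomial on $\rho$ generators, of weights $1\le a_1,\dots,a_\rho<\ell$. Put $\mathcal X=[(\operatorname{Spec}\mathcal A\setminus\text{vertex})/\mathbb G_m]$. Then $\int_{\mathcal X}\xi^i$ is $0$ for $i<\rho-1$ and is $1/\prod a_j$ for $i=\rho-1$.*

*Proof.* The stack is admissible: twist $\mathcal O(1)$ by a sufficiently ample bundle from $T$. We may make any base change that is injective on $B^*_{(\ell)}$. We may also deform $\mathcal A$ over $\mathbb P^1$, because the restrictions from $T\times\mathbb P^1$ to $0$ and to $\infty$ agree.

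Deformation to the normal cone of the vertex replaces $\mathcal A$ by the symmetric algebra of the graded bundle $\mathcal A_{>0}/\mathcal A_{>0}^2$. After passing to flag bundles and deforming extensions to direct sums, we have $\mathcal A=\operatorname{Sym}\bigoplus L_j^\vee$, with line bundles $L_j$.

Next we use Bloch–Gieseker covers. Let $\psi:\mathbb P^n\to\mathbb P^n$ raise the coordinates to the $w$-th power. Then $\int\xi^i\psi_*1=w^i\int\xi^i$ for all $i$, so $\psi_*1=w^n$ by Lemma 1.1(a). Hence base changes of $\psi$ are injective on $B^*_{(\ell)}$. Every line bundle is a ratio of globally generated ones, so we may assume $L_j=K_j^{a_j}$.

Now $\mathbb P(\bigoplus K_j)\to\mathcal X$ is a root cover of degree $\prod a_j$ that preserves $\mathcal O(1)$. Apply Lemma 1.1(a). ∎

### A stack of cyclic configurations

Let $O=\mathbb Z[\zeta]$, with $\zeta$ a primitive $\ell$-th root of unity. Put $\lambda=\zeta-1$ and $\epsilon_i=(\zeta^i-1)/\lambda$ for $0\le i<\ell$. The differences $\epsilon_i-\epsilon_j$, $i\neq j$, are units of $O$. We use the polynomial familiar from the Sekiguchi–Oort–Suwa deformation of Artin–Schreier theory to Kummer theory:
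$$f_t(z)=\prod_i(z-t\epsilon_i)=\frac{(t+\lambda z)^\ell-t^\ell}{\lambda^\ell}\in O[t,z].$$
It satisfies $f_t(z+b)=f_{t+\lambda b}(z)+f_t(b)$. So the group $\mathrm{Aff}$ of substitutions $z\mapsto\alpha z+b$ acts on the family of finite schemes $C_{t,u}=\{f_t(z)+u=0\}$, through
$$(t,u)\mapsto\big(\alpha^{-1}(t+\lambda b),\ \alpha^{-\ell}(u+f_t(b))\big).$$

Fix $r\ge1$ and put $P=\mathbb P^r_O$. Consider triples $(t,u,\varphi)$, where $\varphi:C_{t,u}\to P$ is nonconstant on every geometric fibre. Here "constant" means that the map factors through a reduced point. The triples form an open subscheme of a Weil restriction of $P$, smooth and separated over $O$.

Let $\mathcal Q$ be the quotient stack of this scheme by $\mathrm{Aff}$. Let $\mathcal Z\to\mathcal Q$ be the universal $C_{t,u}$. It is a divisor of degree $\ell$ in an affine line bundle, and it carries a map $\varphi:\mathcal Z\to P$. Let $\mathcal O(1)$ be the line bundle on $\mathcal Q$ given by the cotangent line of this affine line bundle.

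A point of $\mathcal Z$ includes a root of $f_t+u$, which we can translate to $0$. Hence
$$\mathcal Z=[\{(t,0,\varphi)\}/\mathbb G_m].$$
On $\mathcal Z$, the function $t$ is a section of $\mathcal O(-1)$. Its zero locus $\mathcal E$ is the stack of nonconstant jets $\{z^\ell=0\}\to P$ modulo scaling. Thus $\mathcal E\to P$ is a stack as in Lemma 3.2, in which each weight $1,\dots,\ell-1$ occurs $r$ times.

**Lemma 3.3.** *$\mathcal Q$ is admissible over $O$.*

*Proof.* *Properness.* Evaluation at the sections $z=t\epsilon_i$ gives a map $\mathcal Z\to P^\ell$. After an étale covering of $\operatorname{Spec}O$, the scheme $P^\ell$ is covered by charts $(\mathbb A^r)^\ell$, where $\mathbb A^r$ is a hyperplane complement.

Over such a chart, write $\varphi=\sum_{j<\ell}x_jz^j$ with $x_j\in\mathbb A^r$. Then $x_j$ has weight $j$ and $t$ has weight $-1$. The Vandermonde matrix of the $\epsilon_i$ is invertible, so the $y_j=t^jx_j$ are linear coordinates on the chart. Nonconstancy says that $x_1,\dots,x_{\ell-1}$ are not all zero.

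So $\mathcal Z$ is locally the stacky weighted blow-up of the diagonal $y_1=\dots=y_{\ell-1}=0$, with $y_j$ of weight $j$. It is proper over $P^\ell$, and $\mathcal O(w)$ descends to a relatively ample bundle on its coarse space. Since $\mathcal Z\to\mathcal Q$ is finite, flat and surjective, $\mathcal Q$ is proper. Its diagonal is affine, hence finite.

*Stabilizers.* At a geometric point we may assume $u=0$.

If $t\ne0$, the stabilizer of $(t,0)$ is given by $f_t(b)=0$ and $\alpha=1+\lambda b/t$. It is étale of prime order $\ell$ and permutes the roots transitively. So no nontrivial subgroup fixes the nonconstant map $\varphi$.

If $t=0$, some affine coordinate of $\varphi$ is a polynomial $g$ of degree $j$, with $0<j<\ell$. The stabilizer scheme satisfies $\lambda b=0$ and $g(\alpha z+b)=g(z)$. The coefficient of $z^j$ gives $\alpha^j=1$. If $\alpha=1$, the coefficient of $z^{j-1}$ gives $jb=0$. At least one of $j$ and $\lambda$ is invertible in the field, so $b=0$. Thus $\alpha$ embeds the stabilizer in $\mu_w$.

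*Ampleness.* Let $H$ be the norm of $\varphi^*\mathcal O_P(1)$ along $\mathcal Z\to\mathcal Q$. Its pullback to $\mathcal Z$ is the pullback of $\mathcal O(1,\dots,1)$ from $P^\ell$. Put $\mathcal L=\mathcal O(1)\otimes H^{wn}$, with $n\gg0$. Stabilizers act faithfully on $\mathcal L$. The descent of $\mathcal L^w$ is ample on the coarse space of $\mathcal Z$. That space is finite and surjective over the coarse space of $\mathcal Q$, so the descent is ample there too. ∎

### Proof of Proposition 3.1

By Lemma 1.1(b) we may base change along $\mathbb Z\to O$, which has degree $\ell-1$. Embed $Y$ in $P_T=\mathbb P^r_T$, with normal bundle $N$ of rank $c=r-q$.

Choose a root cover $Q'\to\mathcal Q$ that is a scheme, and let $m$ be its degree. Let $Z'$ and $E'$ be the pullbacks of $\mathcal Z$ and $\mathcal E$ to $Q'$. We base change these three schemes to $T$ without changing notation.

Let $R\to Q'$ be the derived Weil restriction of $Z'\times_{P_T}Y\to Z'$ along $Z'\to Q'$. It parametrizes lifts of $\varphi:C_{t,u}\to P_T$ to $Y$. Near a finite fibre of $Z'\to Q'$, the subscheme $Z'\times_{P_T}Y$ is the zero locus of $c$ functions. So $R$ is locally the zero locus of their $\ell c$ coordinates. It therefore defines a class $[R]\in B^{\ell c}(Q')$.

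We compute its pullback to $E'$. There the universal curve is the thickening $\operatorname{Spec}\bigoplus_{j<\ell}\mathcal O(j)$ of the zero section. Lifts of $\varphi$ on the zero section are parametrized by $E'_Y=E'\times_{P_T}Y$.

Extending a lift from order $j-1$ to order $j$ means lifting across a square-zero extension with ideal $\mathcal O(j)$. Since $L_{Y/P_T}=N^\vee[1]$, the obstruction is a section of $N\otimes\mathcal O(j)$, and the space of extensions is its derived zero locus. Hence $[R]|_{E'}$ is the pushforward from $E'_Y$ of $\prod_{j=1}^{\ell-1}e(N\otimes\mathcal O(j))$.

Put $n=(\ell-1)q\ge1$. On $Z'$ we have $[E']=-\xi$. By Lemma 1.1(b),
$$\ell\int_{Q'}\xi^n[R]=\int_{Z'}\xi^n[R]=-\int_{E'_Y}\xi^{n-1}\prod_{j=1}^{\ell-1}e(N\otimes\mathcal O(j)).$$
The last integrand is a polynomial in $\xi$ with coefficients in $B^*(Y)$. Its leading term is $w^c\xi^{(\ell-1)r-1}$. Apply Lemma 3.2 with $\rho=(\ell-1)r$, and pull back from $P$ to $Y$. The lower terms push forward to zero on $Y$, and the leading term pushes forward to $mw^{c-r}$. Therefore
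$$\ell\int_{Q'}\xi^n[R]=-m\,w^{-q}\,[Y].$$
Both $m$ and $w$ are prime to $\ell$. ∎

## 4. Proof of Theorem B

For $q>0$, the group $B^{-q}(T)_{(\ell)}$ has finite exponent by Proposition 2.3(b), and is $\ell$-divisible by Proposition 3.1. So it is zero for every $\ell$, and
$$B^{-q}(T)=0\qquad(q>0).\tag{1}$$
By Proposition 2.3(a), $\omega^*(T)$ vanishes in large degrees. So the graded Nakayama lemma applies, and part 1 follows.

Let $A$ be local, with residue field $\kappa$. The map from $\mathbb L$ is injective by §1. By Nakayama and (1), it remains to show that every $1$-basic class $x$ of degree $\geq0$ lies in $\mathbb Z\cdot1\subset B^*(\operatorname{Spec}A)$.

Represent $x$ on $W$, with $a\ge v$. The singular locus of $W_\kappa$ has dimension less than $v$. By Bertini's theorem, $a$ general hyperplanes cut $W_\kappa$ in the empty scheme if $a>v$, and in a finite étale scheme if $a=v$.

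Suppose $\kappa$ is infinite, and lift such hyperplanes to $A$. Their intersection $Y$ represents $x$. It is proper and quasi-smooth, with empty or étale closed fibre. So it is empty or finite étale over $A$. In the second case it is monogenic, and $[Y]=\deg Y$ by Lemma 1.1(b).

If $\kappa$ is finite, the same choices are possible over its extension of degree $m$, for all large $m$. Lift that extension to a local ring $A[z]/(g)$, with $g$ monic. Lemma 1.1(b) gives $mx\in\mathbb Z\cdot1$. Take two consecutive values of $m$. ∎

## 5. The degree formula

For an integral scheme $X$, let $I(X)\subset\omega^*(X)$ be the ideal spanned by the cycles whose image misses the generic point.

**Proposition 5.1.** *$\omega^*(X)=\mathbb L\cdot1+I(X)$.*

*Proof.* Let $K$ be the function field of $X$. If $K$ is finite, then $X=\operatorname{Spec}K$ and Theorem B applies. So assume $K$ is infinite. By Nakayama it suffices to show that the quotient $\bar B$ of $B^*(X)$ by the image of $I(X)$ is generated by $1$.

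We first note that in $\bar B$ we may cut by sections defined only on generic fibres. Let $W\to X$ be a cycle, $L$ a line bundle on $W$, and $s$ a section of $L$ over $W_K$. There is a nonzero section $g$ of an ample bundle $H$ on $X$ such that $gs$ extends to a section of $L\otimes H$ on $W$. Its zero locus $W'$ has generic fibre $\{s=0\}$. Since $c_1(H)\in I(X)$, we have $\int_Wc_1(L)\gamma=\int_{W'}\gamma$ in $\bar B$, for every $\gamma$.

By (1), Lemma 2.1 and Bertini's theorem over $K$, it follows that $\bar B$ is generated by classes $[Y]$ of degree $0$ with $Y_K$ finite étale and nonempty.

Embed such a $Y$ in $\mathbb P^r_X$, with $r\geq1$. Its codimension is $r$. Choose coordinates $x_0,\dots,x_r$ over $K$ such that $x_0\ne0$ on $Y_K$ and $x_1/x_0$ generates $\mathcal O(Y_K)$. In the coordinates $y_i=x_i/x_0$, the ideal of $Y_K$ is
$$\big(g_1(y_1),\ y_2-g_2(y_1),\ \dots,\ y_r-g_r(y_1)\big).$$
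Here $g_1$ is monic of some degree $\delta$, and $\deg g_i<\delta$ for $i\ge2$. Let $G_i(u_0,u_1)$ be the homogenization of $g_i$ in degree $\delta$.

Consider the divisor $x_1u_0=x_0u_1$ in $\mathbb P^r_K\times\mathbb P^1$. On it, the $r$ bihomogeneous forms
$$G_1,\qquad u_0^\delta x_i-G_ix_0\quad(2\le i\le r)$$
cut out exactly the preimage of $Y_K$. Let $m_1,\dots,m_r$ be their divisor classes. These are integer combinations of the hyperplane classes $h$ of $\mathbb P^r$ and $h'$ of $\mathbb P^1$.

Pull back to $\mathrm{Bl}_Y\mathbb P^r_X\times\mathbb P^1$, with exceptional divisor $D$. After division by the equation of $D$, the $r$ forms have no common zero on the pulled-back divisor over $K$. Hence in $\bar B$, using Lemma 1.1(c),
$$0=\int_{\mathrm{Bl}_Y\mathbb P^r_X\times\mathbb P^1}(h+h')\prod_i(m_i-D)=\int_{\mathbb P^r_X\times\mathbb P^1}(h+h')\Big(\prod_im_i-[Y]\Big).$$
By Lemma 1.1(a), the right side is $\delta-[Y\to X]$. ∎

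From now on $S$ is as in Theorem A, condition (R$_\ell$) holds, and **all groups are localized at $\ell$**. A *regular* alteration is one with regular source.

**Lemma 5.2.** *Let $P$ be a product of projective spaces over $S$, and let $P'\to P$ be a regular $\ell'$-alteration. Then $[P']\in\omega^0(P)$ is a unit.*

*Proof.* By the projective bundle formula and Proposition 5.1, we can write $[P']=n+x+y$. Here $n$ is an integer, $x\in I(S)$, and $y$ lies in the nilpotent ideal generated by the hyperplane classes.

Restrict to the generic point of $P$. Lemma 1.1(b), applied to a tower of simple field extensions, shows that $n$ is the degree of the alteration.

It remains to show that $x^2=0$. The class $x$ is a combination of cycles $g:V\to S$, each with image a closed point $s$. Such a $g$ factors through $\operatorname{Spec}\mathcal O_{S,s}$. By Theorem B, $x$ restricts to an integer there. That integer is $0$, because $x$ vanishes at the generic point. So $x\cdot[V]=g_*g^*x=0$. ∎

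The next proof adapts Annala's method of altering the deformation to the normal cone [An2].

**Lemma 5.3.** *Let $X$ be a quasi-projective derived $S$-scheme. Then $\omega_*(X)$ is generated by the images of the groups $\omega_*(Z)$, for integral closed subschemes $Z\subset X$.*

*Proof.* Let $V\to X$ be a cycle. Embed $V$ as a closed subscheme of an open set $U\subset P=\mathbb P^n_S$. Put $M=M(V/U)$, with exceptional divisor $D$.

Take the classical blow-up of $P\times\mathbb P^1$ along the schematic closure of $V_{\mathrm{cl}}\times0$. Let $\bar M'$ be a regular $\ell'$-alteration of it, and let $M'\subset\bar M'$ be the part over $U\times\mathbb P^1$. There is a projective map $M'\to M$. Put
$$W=M'\times_M(V\times\mathbb P^1).$$
This is projective over $V$. It is quasi-smooth over $M'$, hence over $S$.

By Lemma 5.2, $\varepsilon=[\bar M']\in\omega^0(P\times\mathbb P^1)$ is a unit. Consider $\varepsilon^{-1}c_1(\mathcal O_{\mathbb P^1}(1))\in\omega^*(W)$. The fibre $W_\infty\to V$ is a base change of $\bar M'\to P\times\mathbb P^1$. So this class maps to $[V]$ in $\omega_*(X)$.

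Now write the fibre of $M'$ over $0$ as $\sum m_jF_j$, with $F_j$ prime divisors. By the formal group law, the same class is a sum of pushforwards from the schemes $W_j=W\times_{M'}F_j$.

If $F_j$ does not map into $D$, it maps into $\mathrm{Bl}_VU$, and $W_j$ is empty. Otherwise $W_j=F_j\times_DV$. Since $V\to D$ is a section of $D\to V$, the map $W_j\to X$ then factors as $W_j\to F_j\to X$. It therefore factors through the integral image of $F_j$ in $X$. ∎

**Proposition 5.4.** *Let $X$ be integral and quasi-projective over $S$, and let $Y\to X$ be a regular $\ell'$-alteration. Then $\omega_*(X)$ is generated over $\mathbb L$ by $[Y]$ and the images of the $\omega_*(Z)$, for integral closed $Z\subsetneq X$.*

*Proof.* Choose an immersion $X\subset P=\mathbb P^n_S$ and a closed immersion $Y\subset X\times\mathbb P^m$. Let $\eta$ be the generic point of $X$, and let $K'$ be the function field of $Y$.

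Lifting successive minimal polynomials gives a finite flat local $\mathcal O_{P,\eta}$-algebra $A'$ with closed fibre $K'$. This algebra is regular, hence a domain. The point $\operatorname{Spec}K'\to\mathbb P^m$ lifts to $A'$. The lift embeds $\operatorname{Spec}A'$ as a closed subscheme of $\mathbb P^m$ over $\mathcal O_{P,\eta}$.

Let $P_1\subset P\times\mathbb P^m$ be its closure. Then $P_1\to P$ is an $\ell'$-alteration, and its only point over $\eta$ is the generic point of $Y$. Let $P'\to P_1$ be a regular $\ell'$-alteration.

For every cycle $V\to X$, the class of $V\times_PP'$ is a unit in $\omega^0(V)$, by Lemma 5.2. So $\omega_*(X\times_PP')\to\omega_*(X)$ is surjective. An integral closed subscheme of $X\times_PP'$ that dominates $X$ maps to $X$ through $Y$, by the construction of $P_1$. By Lemma 5.3, $\omega_*(X)$ is therefore generated by the images of $\omega_*(Y)$ and of the $\omega_*(Z)$.

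Finally, $\omega_*(Y)=\mathbb L\cdot1+I(Y)$ by Proposition 5.1. If a cycle $V\to Y$ misses the generic point, apply Lemma 5.3 to $V$ itself. This shows that its class in $\omega_*(X)$ comes from the $\omega_*(Z)$. ∎

Take $X=Y=S$ and use Theorem B for the residue fields. We find that $\omega_*(S)$ is generated over $\mathbb L$ by $1$ and the classes of closed points. A principal divisor has class $c_1(\mathcal O)=0$. So $\omega_*(S)=\mathbb L$ when $\operatorname{Pic}S=0$, which is the last assertion of Theorem A.

## 6. Comparison with MGL

Put $H_n(X)=MGL^{BM}_{2n,n}(X)$. We need three inputs from motivic homotopy theory.

**(M1) Fundamental classes.** Quasi-smooth maps have fundamental classes and Gysin maps in $MGL^{BM}$. They are compatible with composition, derived base change and localization sequences. The zero locus of a section of a vector bundle represents its Euler class [DJK, Kh].

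The double point relation holds in $H_*$ by the usual computation [LP]. Indeed, write the formal group law as $u+v+uvF^{1,1}(u,v)$. Then $[\mathbb P(L\oplus\mathcal O)]=-F^{1,1}(c_1L,c_1L^{-1})$, and $\mathcal O(D_1+D_2)$ is trivial on $D_1\cap D_2$.

We obtain a map $\theta:\omega_*(X)\to H_*(X)$. It preserves products and first Chern classes, so it is $\mathbb L$-linear.

**(M2) Fields.** Let $K$ be a field. The group $MGL_{2*+i,*}(K)$ is zero for $i<0$ and is $\mathbb L$ for $i=0$. For $i=1$ it is generated over $\mathbb L$ by the classes $\{f\}\in MGL^{1,1}(K)$ of units $f\in K^\times$.

This is read off from the slice spectral sequence, as in [LT, §6]. The slices are given by [Ho] if $\ell\ne\operatorname{char}K$, and by [BH] in general.

**(M3) Purity at points.** For a point $\eta\in X$, let $MGL^{BM}_{*,*}(\eta)$ be the colimit over the nonempty open subsets of its closure. Then multiplication by the fundamental class $[\eta]$ identifies $MGL^{*,*}(\kappa(\eta))$ with $MGL^{BM}_{*,*}(\eta)$.

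Absolute purity holds for regular schemes over a field [DFJK, Appendix C]. This gives (M3) in equal characteristic. In mixed characteristic it reduces (M3), using continuity, to the claim that the purity map
$$\Sigma^{-2,-1}i^*MGL\to i^!MGL$$
is an equivalence for each closed point $i:s\to S$. For this claim we use three results recalled in [CD, §§2.1–2.2]:

* the purity map at $i$ is an equivalence for $H\mathbb Z$ (Frankland–Spitzweck);
* the slices are $s_qMGL=\Sigma^{2q,q}H\mathbb Z\otimes\mathbb L_q$, compatibly with pullback [BH];
* the effective covers satisfy $\lim_qf_qMGL=0$ over finite-dimensional Noetherian schemes (Chen; see [CD, (4)]).

By the first two results, the cofibres of the purity maps for the $f_qMGL$, $q\geq0$, form a constant tower, and $i^*f_qMGL_S=f_qMGL_s$. The functor $i^!$ preserves limits. So by the third result the limit of this tower is zero, which proves the claim.

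### Proof of Theorem A for MGL

The argument follows the outline of [Le]. By Lemma 5.3, $\omega_*(X_{\mathrm{red}})\to\omega_*(X)$ is surjective, while $H_*(X_{\mathrm{red}})=H_*(X)$. So we may assume $X$ is reduced, and we use Noetherian induction.

Fix a generic point $\eta$ of $X$. Let $\omega'$ and $H'$ be the colimits of $\omega_*(Z)$ and $H_*(Z)$ over the reduced closed subschemes $Z$ not containing $\eta$. By induction, $\theta:\omega'\to H'$ is an isomorphism. By localization, (M2) and (M3), there is an exact sequence
$$MGL^{BM}_{2*+1,*}(\eta)\xrightarrow{\ \partial\ }H'\to H_*(X)\to\mathbb L\cdot[\eta],$$
whose last term is free of rank one.

Let $Y$ be a regular $\ell'$-alteration of the closure of $\eta$, of degree $\delta$. Then $\theta[Y]$ restricts to $\delta[\eta]$. So $\theta$ is surjective.

By Lemma 5.3 and Proposition 5.4, $\omega_*(X)=\mathbb L[Y]+\operatorname{im}\omega'$. Hence every element of $\ker\theta$ comes from some $\alpha\in\omega'$ with $\theta(\alpha)\in\operatorname{im}\partial$. Since $\theta$ is injective on $\omega'$, it suffices to prove
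$$\operatorname{im}\partial\subset\theta\big(\ker(\omega'\to\omega_*(X))\big).\tag{2}$$

By (M2), the left side is generated over $\mathbb L$ by the classes $\partial(\{f\}[\eta])$, for $f\in\kappa(\eta)^\times$. Given $f$, choose $Y$ so that $f$ defines a morphism $Y\to\mathbb P^1_S$. The difference of fibres $\beta=[Y_0]-[Y_\infty]\in\omega'$ maps to zero in $\omega_*(X)$.

On $\mathbb P^1_S$ we have $\partial(\{t\}[\mathbb G_m])=\pm([0]-[\infty])$. Pull this identity back to $Y$ by the Gysin map, and push it forward to $X$. The projection formula gives
$$\theta(\beta)=\pm\,\delta\,\partial(\{f\}[\eta]).$$
Since $\delta$ is a unit, (2) follows. ∎

### Proof of Theorem A for $E\in\mathcal C$

The same Noetherian induction, with (M2) and (M3), shows that $MGL^{BM}_{a,b}(X)=0$ for $a<2b$.

Embed $X$ as a closed subscheme of a smooth $M$. The object $M/(M\setminus X)$ is compact. So for each $n$, the spectrum with homotopy groups $\pi_i=E^{BM}_{2n+i,n}(X)$ is a colimit-preserving functor of $E$. It is connective on the generators $\Sigma^{2m,m}MGL$, hence on all of $\mathcal C$.

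On connective spectra, $\pi_0$ preserves colimits. Therefore both sides of
$$H_*(X)\otimes_{H_*(S)}E_{2*,*}(S)\to E^{BM}_{2*,*}(X)$$
are colimit-preserving functors from $\mathcal C$ to graded abelian groups. The map is an isomorphism on the generators, hence on $\mathcal C$. Substituting $H_*=\omega_*$ completes the proof. ∎

## References

* [Al] J. Alper, *Good moduli spaces for Artin stacks*, Ann. Inst. Fourier 63 (2013).
* [An1] T. Annala, *Chern classes in precobordism theories*, arXiv:1911.12493.
* [An2] T. Annala, *Algebraic Spivak's theorem and applications*, arXiv:2101.04162.
* [An3] T. Annala, *Derived algebraic cobordism*, arXiv:2203.12096.
* [AOV] D. Abramovich, M. Olsson, A. Vistoli, *Tame stacks in positive characteristic*, Ann. Inst. Fourier 58 (2008).
* [AY] T. Annala, S. Yokura, *Bivariant algebraic cobordism with bundles*, arXiv:1911.12484.
* [BH] T. Bachmann, M. J. Hopkins, *Motivic Eilenberg–Mac Lane spaces at the characteristic*, arXiv:2611.02320.
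* [CD] X. Chen, H. Ding, *Comparison of Lazard ring and diagonal of algebraic cobordism*, arXiv:2612.15456.
* [DFJK] F. Déglise, J. Fasel, F. Jin, A. Khan, *On the rational motivic homotopy category*, arXiv:2005.10147.
* [DJK] F. Déglise, F. Jin, A. Khan, *Fundamental classes in motivic homotopy theory*, arXiv:1805.05920.
* [Fu] W. Fulton, *Intersection Theory*, 2nd ed., Springer, 1998.
* [Ho] M. Hoyois, *From algebraic cobordism to motivic cohomology*, J. reine angew. Math. 702 (2015).
* [ILO] L. Illusie, Y. Laszlo, F. Orgogozo (eds.), *Travaux de Gabber*, Astérisque 363–364 (2014).
* [Kh] A. Khan, *Virtual fundamental classes of derived stacks I*, arXiv:1909.01332.
* [KR] A. Khan, D. Rydh, *Virtual Cartier divisors and blow-ups*, arXiv:1802.05702.
* [KV] J. Kollár, C. Voisin, *Flat pushforwards of Chern classes and the smoothability of cycles below the middle dimension*, Ann. of Math. 200 (2024).
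* [La] T. Y. Lam, *Serre's Problem on Projective Modules*, Springer, 2006.
* [Le] M. Levine, *Comparison of cobordism theories*, J. Algebra 322 (2009).
* [LM] M. Levine, F. Morel, *Algebraic Cobordism*, Springer, 2007.
* [LP] M. Levine, R. Pandharipande, *Algebraic cobordism revisited*, Invent. Math. 176 (2009).
* [LT] M. Levine, G. S. Tripathi, *Quotients of MGL, their slices and their geometric parts*, arXiv, January 2015.
* [Qu] D. Quillen, *Elementary proofs of some results of cobordism theory using Steenrod operations*, Adv. Math. 7 (1971).
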